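\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Lp}{\mathscr L_\psi}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pD}{{}^{\mathrm p}\!D}

\begin{document}

\title{Short Kloosterman Sums and Exponent Pairs\\ over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hooley's Hypothesis $R^\ast$ over $\Fq[t]$ for arbitrary
moduli, with an explicit exponent $\varepsilon$ which tends to $0$ as
the characteristic grows. Sawin and Shusterman proved it for
squarefree moduli. We also prove, in the same sense, the analogue of
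the exponent pair conjecture for monomial phases with rational
exponent. As an application, we count the solutions of
$fg\equiv A \bmod Q$ in boxes of side slightly larger than
$|Q|^{2/3}$.

\medskip
\noindent {\bf Key words:} incomplete Kloosterman sum, exponent pair,
stationary phase, $\ell$-adic Fourier transformation.

\medskip
\noindent {\bf Mathematics Subject Classification:} 11L05, 11L07,
11T55, 14F20.
\end{abstract}

\section*{Introduction}

An exponential sum with $N$ terms and a non-degenerate phase is
expected to have size about $\sqrt N$, even if $N$ is only a small
power of the modulus or of the size of the phase. Two classical
conjectures make this precise. Hooley's Hypothesis $R^\ast$
(\cite{H1}, \cite{H2}) predicts that
$$\sum_{x\in I,\ (x,Q)=1}
\exp\Big(2\pi i\,\frac{A\bar x+Bx}{Q}\Big)
\ll_\varepsilon |I|^{1/2}(A,Q)^{1/2}Q^\varepsilon$$
for intervals $I$ of at most $Q$ integers, where $\bar x$ is the
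inverse of $x$ modulo $Q$. The exponent pair conjecture (\cite{M}
Chapter 3) says that $(\varepsilon,\frac12+\varepsilon)$ is an
exponent pair. For a monomial phase with exponent $c<1$, $c\neq0$,
this means
$$\sum_{x\in I}\exp\big(2\pi i\,T(x/N)^c\big)\ll_{c,\varepsilon}
N^{1/2}T^\varepsilon$$
for all $T\geq N$ and all intervals $I\subset[N,2N]$. Both conjectures
are open. Over $\Fq[t]$, with $q$ fixed but large in terms of
$\varepsilon$, Sawin and Shusterman \cite{SS} proved the first one for
squarefree $Q$. Their method attaches a sheaf on the affine line to
each root of $Q$. At a multiple root the local phase is a function on
a space of jets, and there is no such sheaf. The second conjecture
lies at the opposite extreme, where the modulus has a single root of
high multiplicity. In this paper we treat all moduli, and obtain both
estimates over $\Fq[t]$ when the characteristic is large in terms of
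$\varepsilon$.

\medskip
We fix the following notations. Let $\Fq$ be a finite field of
characteristic $p$, let $K$ be an algebraic closure of $\Fq$, and let
$\ell\neq p$ be a prime. We identify $\Ql$ with $\mathbb C$, and
choose a nontrivial character $\psi:\Fq\to\mathbb C^\ast$. A sheaf
means a constructible $\Ql$-sheaf. For a regular function $G$ on a
variety, $\Lp(G)$ is the Artin-Schreier sheaf with trace function
$\psi(G)$. Tate twists are omitted over $K$.

For $\alpha=\sum\alpha_it^i\in\Fq((1/t))$, set
$$|\alpha|=q^{\deg\alpha},\qquad e(\alpha)=\psi(\alpha_{-1}).$$
An interval in $\Fq[t]$ is a set of the form
$$I=\{f\in\Fq[t]\;|\;\deg(f-f_0)<n\}\qquad (f_0\in\Fq[t],\ n\geq0),$$
and $|I|=q^n$ is its cardinality. For a monic polynomial $f$ of degree
$d$, let $\langle f\rangle=f/t^d$. It lies in the pro-$p$ group
$1+t^{-1}\Fq[[1/t]]$. So $\langle f\rangle^c$ is defined for any
rational number $c$ with denominator prime to $p$. It plays the role
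of $(x/N)^c$. We can now state the two estimates.

\begin{theorem} Let $r\geq1$ be an integer such that $p$ does not
divide $r(r+1)$, and let
$$\varepsilon=\frac{r+1}{p}+\frac{\log\big(2(r+3)^3\big)}{\log q}.$$
For any nonconstant monic $Q\in\Fq[t]$, any $A\in\Fq[t]$, any
$\beta\in\Fq((1/t))$, and any interval $I$ with $|I|\leq|Q|$, we have
$$\bigg|\sum_{f\in I,\ (f,Q)=1}e\Big(\frac{A\bar f^{\,r}}{Q}+\beta
f\Big)\bigg|\leq 3q\,|I|^{1/2}\,|(A,Q)|^{1/2}\,|Q|^\varepsilon.$$
The term $\frac{r+1}{p}$ can be omitted from $\varepsilon$ if every
prime factor of $Q$ occurs with exponent less than $\frac{p}{r+1}$.
\end{theorem}

\begin{theorem} Let $c=a/b$, where $a,b$ are integers such that
$b\geq1$, $a<b$, and $p$ does not divide $ab(b-a)$. Let
$$\varepsilon=\frac{|a|+b}{p}+\frac{3\log(|a|+b+2)}{\log q}.$$
Let $d\geq0$ and $N=q^d$, let $\alpha,\beta\in\Fq((1/t))$, and suppose
$T=|\alpha|\geq N$. For any interval $I$ consisting of monic
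polynomials of degree $d$, we have
$$\bigg|\sum_{f\in I}e\big(\alpha\langle f\rangle^c+\beta f\big)\bigg|
\leq 3q^{3/2}N^{1/2}(q^2T)^\varepsilon.$$
\end{theorem}

Theorem 0.1 for $r=1$ and $\beta=B/Q$ is Hypothesis $R^\ast$, with
$$\varepsilon=\frac2p+\frac{\log128}{\log q}.$$
So for any prescribed $\varepsilon>0$, the hypothesis holds over every
finite field of sufficiently large characteristic. The field stays
fixed while the modulus and the interval grow. The case where $r=2$
and $Q$ is a square is the analogue of the hypothesis used by Fouvry
\cite{F} in his study of the Pell equation.

Note that for a given field we do not get arbitrarily small
$\varepsilon$. The same is true in \cite{SS}, but there only $q$ has
to be large, whereas we also need $p$ to be large if $Q$ is divisible
by high powers. Note also that the definition of an exponent pair
allows phases which are only approximately monomial. Theorem 0.2 does
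not cover such perturbations.

\medskip
For squarefree $Q$ prime to $A$ and for $r=1$, the bound in \cite{SS}
is $q^{1/2}|I|^{1/2}4^{\deg Q}$. It is sharper than ours, and it
extends to a large class of trace functions. For a general modulus,
completing the sum gives a nontrivial bound only when $|I|$ exceeds
$|Q|^{1/2}$, and Bagshaw \cite{B} estimates shorter bilinear
Kloosterman sums by analytic methods. Over $\mathbb Z$, power savings
below the range of completion are known for special moduli, such as
well factorable moduli (Heath-Brown \cite{HB}) and high powers of a
prime. They are much smaller than the conjectured savings. The
introduction of \cite{SS} surveys these results and the applications
of Hypothesis $R^\ast$.

\medskip
Both theorems come from one vanishing theorem. Let $Q\in K[t]$ be monic
of degree $h\geq1$, let $D$ be the set of its roots, and let $m_x$ be
the multiplicity of $x\in D$. Regard $W=K[t]/(Q)$ as an affine space
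of dimension $h$, and its group of units $W^\times$ as an open subset.
Let $A\in K[t]$ be prime to $Q$, let $w=A/Q$, and let $k$ be an
integer. Then
$$F(f)=\sum_{x\in D}\res_x(wf^k\,\mathrm dt)$$
is a regular function on $W^\times$. For $1\leq n\leq h$, let
$V\subset W$ be the space of polynomials of degree less than $n$.

\begin{theorem} Suppose $k<0$ and $p$ does not divide $k(k-1)$. Let
$u,v$ be positive integers such that $(1-k)v\equiv u\bmod p$, and set
$$\kappa=\max(u,v),\qquad
h_1=\sum_{x\in D,\ m_x\geq p/\kappa}m_x,\qquad
\delta=\frac{2\kappa h_1}{p}.$$
For any $b\in W$ and any linear form $\lambda$ on $W$, we have
$$H^i_c\big((b+V)\cap W^\times,\Lp(F+\lambda)\big)=0\quad
\hbox{for all } i>n+\delta+2.$$
\end{theorem}

Let us explain the proof. As in \cite{SS}, we move the interval $b+V$
by translations, and control the resulting family by the Fourier
transformation. One then has to show that the family is locally
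trivial at most points at infinity of the interval. The difficult
points are the polynomials $f$ which vanish at a multiple root of $Q$.
The new observation is that $\res(wf^k\mathrm dt)$ has a large group
of symmetries. A residue does not change under a change of the local
parameter, and the effect of such a change on $w\,\mathrm dt$ can be
absorbed by multiplying $f$ by a unit. We use these symmetries to undo
the translations.

They fail to do so only if there is a nonzero covector $\xi$
orthogonal to $V$ which behaves like the derivative of the phase. In
the classical stationary phase method, the critical points of
$wf^k+\xi f$ satisfy $\xi=-kwf^{k-1}$, and hence
$$\frac{\mathrm d\xi}{\xi}+(1-k)\frac{\mathrm df}{f}=0.$$
In our situation this becomes an identity of rational functions, and
it prevents most of the zeros of $f$ and $\xi$ from moving. The idea
of stratifying by the multiplicities of these zeros and bounding
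tangent spaces by logarithmic differentiation is taken from Sawin's
work \cite{S} on Waring's problem. The principle that a small singular
locus forces the cohomology to vanish in high degrees goes back to
Hooley and Katz; see \cite{K1}.

\medskip
Here is an application. Denote by $\varphi(Q)$ the number of units
modulo $Q$, by $\mathrm d(Q)$ the number of monic divisors of $Q$, and
set
$$\mathrm{Kl}(A,g;Q)=\sum_{f\bmod Q,\ (f,Q)=1}
e\Big(\frac{A\bar f+gf}{Q}\Big).$$

\begin{proposition} Suppose $p$ is odd, and let
$\varepsilon=\frac2p+\frac{\log128}{\log q}$. Let $Q\in\Fq[t]$ be
nonconstant and monic, let $A$ be prime to $Q$, and let $I,J$ be
intervals with $|I|,|J|\leq|Q|$.

(i) The number $R$ of pairs $(f,g)\in I\times J$ such that
$fg\equiv A\bmod Q$ satisfies
$$\bigg|R-\frac{\varphi(Q)\,|I|\,|J|}{|Q|^2}\bigg|\leq
4q\,\mathrm d(Q)\,|I|^{1/2}|Q|^\varepsilon.$$

(ii) We have
$$\bigg|\sum_{g\in I}\mathrm{Kl}(A,g;Q)\bigg|\leq
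3q\,|I|^{1/2}|Q|^{1/2+\varepsilon}.$$
\end{proposition}

Part (i) is an asymptotic formula for
$|I|=|J|\geq|Q|^{2/3+\varepsilon}$ as $\deg Q\to\infty$. The Weil
bound gives the exponent $3/4$ in place of $2/3$.

\medskip
In \S 1 we study the family of translated intervals at infinity. In
\S 2 we prove Theorem 0.3, and deduce Theorems 0.1 and 0.2 from it.
Proposition 0.4 is proved in \S 3.

\section{Main lemmas}

In this section all varieties are over $K$, and we keep the notations
and the assumptions of Theorem 0.3. Since $k(k-1)$ is even, $p$ is
odd. For $x\in D$, take $s=t-x$ as the local parameter, and let
$W_x=K[[s]]/(s^{m_x})$. We have
$$W=\bigoplus_{x\in D}W_x,\qquad F=\sum_{x\in D}F_x,\qquad
F_x(f)=\res(wf^k),$$
where $\res$ denotes the coefficient of $s^{-1}$. The Laurent series
$w$ has a pole of order exactly $m_x$. Every linear form on $W_x$ is
of the form $f\mapsto\res(\xi f)$ with $\xi\in s^{-m_x}K[[s]]$. When
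$x$ is fixed we write $m$ for $m_x$, and a prime denotes
differentiation with respect to $s$.

We begin with complete sums. The following is the cohomological form
of the usual evaluation of Kloosterman sums modulo prime powers
(\cite{IK} \S 12.3).

\begin{lemma} For any linear form $\lambda$ on $W$, we have
$H_c^i(W^\times,\Lp(F+\lambda))=0$ for all $i>h$.
\end{lemma}

\begin{proof} By the K\"unneth formula, it is enough to show
$H^i_c(W_x^\times,\Lp(G))=0$ for $i>m$, where
$G(f)=\res(wf^k+\xi f)$ and $\xi\in s^{-m}K[[s]]$.

If $m=1$, then $G$ is a function on $\mathbb G_m$ with a pole of order
$-k$ at $0$. This order is prime to $p$, so $\Lp(G)$ is nonconstant
and $H^2_c$ vanishes.

Suppose $m\geq2$. Let $m_0=\lfloor m/2\rfloor$ and $m_1=m-m_0$. Write
$f=g+s^{m_1}y$ with $\deg g<m_1$, $g(0)\neq0$ and $\deg y<m_0$. As
$2m_1\geq m$, we have
$$G(f)=G(g)+\res\big((kwg^{k-1}+\xi)s^{m_1}y\big).$$
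The second term is linear in $y$, and it is identically zero if and
only if
$$g^{k-1}\equiv-\frac{\xi}{kw}\mod s^{m_0}.$$
Let $Z$ be the variety of those $g$ satisfying this congruence. The
Artin-Schreier sheaf of a nonzero linear form has no compactly
supported cohomology. Hence
$$H^i_c(W_x^\times,\Lp(G))\cong H_c^{i-2m_0}(Z,\Lp(G)).$$
Since $k-1$ is prime to $p$, the congruence has only finitely many unit
solutions modulo $s^{m_0}$. If $m=2m_0$, then $Z$ is finite and we are
done. If $m=2m_0+1$, then $Z$ is a finite disjoint union of lines
$\{g_0+\eta s^{m_0}\;|\;\eta\in K\}$. Since $3m_0\geq m$, the
restriction of $G$ to such a line is a quadratic polynomial in $\eta$,
with leading coefficient
$$\frac{k(k-1)}{2}\res\big(wg_0^{k-2}s^{2m_0}\big)\neq0.$$
As $p$ is odd, we get $H_c^2(Z,\Lp(G))=0$.
\end{proof}

Next we construct the symmetries of $F_x$. Let
$$T_x=\{\tau=(\tau_0,\ldots,\tau_{m-1})\in K^m\;|\;\tau_0\neq-1\}.$$
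For $\tau\in T_x$, consider the local parameter
$$\sigma_\tau=(1+\tau_0)^k\big(s+\tau_1s^2+\cdots+\tau_{m-1}s^m\big).$$
The power series $w(\sigma_\tau)\sigma_\tau'/w$ has constant term
$(1+\tau_0)^{k(1-m)}$. Since $k$ is prime to $p$, there is a unique
power series $U_\tau$ such that
$$U_\tau^k=\frac{w(\sigma_\tau)\sigma_\tau'}{w},\qquad
U_\tau(0)=(1+\tau_0)^{1-m},$$
and its coefficients are regular functions on $T_x$. Define a morphism
$$T_x\times W_x\to W_x,\qquad (\tau,f)\mapsto\tau\cdot f
=U_\tau\,f(\sigma_\tau).$$
We have $0\cdot f=f$. For $i\geq0$ and $f\in K[[s]]$, set
$$\partial_if=s^{i+1}f'+\frac{(s^{i+1}w)'}{kw}\,f.$$
The operator $\partial_i$ maps $s^lK[[s]]$ into $s^{l+i}K[[s]]$ for
each $l\geq 0$. So it acts on $W_x$, and it acts by $0$ if $i\geq m$.

\begin{lemma} (i) The element $\tau\cdot f$ is a unit if and only if
$f$ is a unit. In this case we have $F_x(\tau\cdot f)=F_x(f)$.

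(ii) The differential of $\tau\mapsto\tau\cdot f$ at $\tau=0$ is
$$\Delta_f(\tau)=k\tau_0\,\partial_0f+\tau_1\,\partial_1f+\cdots
+\tau_{m-1}\,\partial_{m-1}f.$$
\end{lemma}

\begin{proof} The first statement of (i) is clear. The second follows
from the identity
$$w\,(\tau\cdot f)^k\,\mathrm ds
=w(\sigma_\tau)f(\sigma_\tau)^k\,\mathrm d\sigma_\tau$$
and the independence of the residue of the local parameter. For (ii),
let $\eta^2=0$ and $\sigma=s+\eta s^{i+1}$. Then
$$f(\sigma)=f+\eta s^{i+1}f',\qquad
\frac{w(\sigma)\sigma'}{w}=1+\eta\frac{(s^{i+1}w)'}{w}.$$
So the corresponding transform of $f$ is $f+\eta\,\partial_if$. To the
first order in $\tau$, we have
$\sigma_\tau=s+k\tau_0s+\tau_1s^2+\cdots+\tau_{m-1}s^m$, and (ii)
follows.
\end{proof}

The next lemma describes the covectors orthogonal to the image of
$\Delta_f$.

\begin{lemma} For $j\geq1$, let $Y_x(j)$ be the $K$-vector space
spanned by those $s^l$ for which
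$$p\mid l,\qquad (1-k)j\leq l<m-kj.$$

(i) We have $\dim Y_x(j)\leq\kappa m/p$. In particular, $Y_x(j)=0$ if
$m<p/\kappa$.

(ii) Let $f\in K[[s]]$ have order $j$, and let $\xi\in s^{-m}K[[s]]$.
Suppose $\res(\xi\,\partial_if)=0$ for $0\leq i<m$. Then there exists
$y\in Y_x(j)$ such that
$$\xi f-ywf^k\in K[[s]].$$
\end{lemma}

\begin{proof} (i) Write $l=(1-k)j+i$ with $0\leq i<m-j$. We have
$uj+vi\equiv vl\equiv0\bmod p$. So the integers $uj+vi$ are distinct
positive multiples of $p$, and they are less than $\kappa m$.

(ii) The equality $\res(\xi\,\partial_if)=0$ also holds for $i\geq m$.
Let $\Omega=wf^k$ and $\Theta=\xi f/\Omega$. The order of $\Omega$ is
$kj-m$, so we can write
$$\Theta=\sum_{l\geq(1-k)j}c_ls^l.$$
We have $k\,\partial_if=f\,(s^{i+1}\Omega)'/\Omega$. A derivative has
residue $0$. So for every $i\geq0$ we have
$$0=k\res(\xi\,\partial_if)=\res\big(\Theta\,(s^{i+1}\Omega)'\big)
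=-\res\big(s^{i+1}\Omega\,\Theta'\big).$$
Therefore $\Omega\,\Theta'$ has order at least $-1$. This means
$lc_l=0$ for all $l<m-kj$. Let $y=\sum_{l<m-kj}c_ls^l$. Then
$y\in Y_x(j)$, and $\xi f-y\Omega=(\Theta-y)\Omega$ lies in $K[[s]]$.
\end{proof}

Let $f\in V$ be nonzero, and let $D_0=\{x\in D\;|\;f(x)=0\}$. Set
$$W_0=\bigoplus_{x\in D_0}W_x,\qquad T_0=\prod_{x\in D_0}T_x,$$
and let $\mathrm{pr}:W\to W_0$ be the projection. Here the subscript
$0$ refers to the set $D_0$. Working component by component, we get a
morphism $T_0\times W_0\to W_0$, and a linear map
$\Delta_f:K^{\dim W_0}\to W_0$. We call $f$ {\it transversal} if
$$\mathrm{pr}(V)+\mathrm{im}\,\Delta_f=W_0.$$
This depends only on the point $[f]$ of the projective space
$\mathbb P(V)$ of lines in $V$. Denote by
$\Sigma\subset\mathbb P(V)$ the set of points which are not
transversal.

\begin{lemma} The set $\Sigma$ is contained in a closed subset of
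$\mathbb P(V)$ of dimension at most $\delta$.
\end{lemma}

\begin{proof} Let $[f]\in\Sigma$, with $f$ monic. There is a nonzero
linear form on $W_0$ vanishing on $\mathrm{pr}(V)$ and on
$\mathrm{im}\,\Delta_f$. We can write it as
$$g\mapsto\sum_{x\in D_0}\res_x(\xi g\,\mathrm dt),$$
where $\xi\in K(t)$ is nonzero, vanishes at $\infty$, is regular
outside $D_0$, and has a pole of order at most $m_x$ at each
$x\in D_0$. By the residue theorem, the vanishing on $\mathrm{pr}(V)$
means $\deg\xi\leq-n-1$. Hence $\xi f$ vanishes at $\infty$. Let $j_x$
be the order of $f$ at $x$. By Lemmas 1.2 (ii) and 1.3 (ii), there
exist $y_x\in Y_x(j_x)$ such that
\begin{equation}
\xi f-y_xwf^k \hbox{ is regular at } x\quad\hbox{for every }x\in D_0.
\end{equation}

Let $a_1,\ldots,a_M$ be the distinct zeros of $\xi f$ in $K-D_0$. Then
\begin{equation}
f=\prod_{x\in D_0}(t-x)^{j_x}\prod_{i=1}^M(t-a_i)^{\mu_i},\qquad
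\xi=\gamma\prod_{x\in D_0}(t-x)^{l_x}\prod_{i=1}^M(t-a_i)^{\nu_i},
\end{equation}
where $\gamma\in K^\ast$, $l_x\in\mathbb Z$, $\mu_i,\nu_i\geq0$ and
$\mu_i+\nu_i\geq1$. By (1) and Lemma 1.3 (i), $\xi f$ can have poles
only at those $x$ with $m_x\geq p/\kappa$. So it has at most $h_1$
poles counted with multiplicities, and hence
\begin{equation}
\sum_{i=1}^M(\mu_i+\nu_i)\leq h_1.
\end{equation}

Only finitely many systems $(D_0,M,j_x,l_x,\mu_i,\nu_i)$ occur as $[f]$
goes over $\Sigma$. Fix one of them. Let $P$ be the variety of
tuples $(\gamma,a_1,\ldots,a_M)$ such that $\gamma\neq0$ and the $a_i$
are distinct and outside $D_0$, and let $Y=\prod_{x\in D_0}Y_x(j_x)$.
Define $f$ and $\xi$ on $P$ by (2). The Laurent coefficients of
$\xi f$ and of $f^k$ at $x\in D_0$ are regular functions on $P$. So
(1) defines a closed subscheme $Z$ of $P\times Y$. The set $\Sigma$ is
covered by the images of these finitely many schemes under the
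morphisms given by $[f]$. By Lemma 1.3 (i), we have
$\dim Y\leq\kappa h_1/p$. It therefore suffices to show that the fibers
of $Z\to Y$ have dimension at most $\kappa h_1/p$.

Let $(\dot\gamma,\dot a_1,\ldots,\dot a_M)$ be a tangent vector to such
a fiber at a closed point. The corresponding variations of $f$ and
$\xi$ are given by
$$\frac{\dot f}{f}=-\sum_i\frac{\mu_i\dot a_i}{t-a_i},\qquad
\frac{\dot\xi}{\xi}=\frac{\dot\gamma}{\gamma}
-\sum_i\frac{\nu_i\dot a_i}{t-a_i}.$$
Differentiating (1) with $y_x$ fixed, we see that
$$\xi f\Big(\frac{\dot\xi}{\xi}+\frac{\dot f}{f}\Big)
-ky_xwf^k\,\frac{\dot f}{f}$$
is regular at $x$. Since $\dot f/f$ is regular at $x$, we may replace
$y_xwf^k$ by $\xi f$ in this statement, again by (1). So the rational
function
$$\xi f\Big(\frac{\dot\xi}{\xi}+(1-k)\frac{\dot f}{f}\Big)
=\xi f\Big(\frac{\dot\gamma}{\gamma}
-\sum_i\frac{(\nu_i+(1-k)\mu_i)\dot a_i}{t-a_i}\Big)$$
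is regular on $D_0$. It is regular at each $a_i$ because $\xi f$
vanishes there, it is regular at all other finite points, and it
vanishes at $\infty$. Hence it is $0$. We conclude that
$\dot\gamma=0$, and that $(\nu_i+(1-k)\mu_i)\dot a_i=0$ for all $i$.
Multiplying by $v$, we get $\dot a_i=0$ unless $p$ divides
$v\nu_i+u\mu_i$. This integer is positive. So for each exceptional $i$
we have $\kappa(\mu_i+\nu_i)\geq p$, and by (3) there are at most
$\kappa h_1/p$ such $i$. This bounds the dimension of the tangent
space, and hence that of the fiber.
\end{proof}

We now introduce the family of translates. Choose a subspace $B$ with
$W=V\oplus B$. Let $\overline V=\mathbb P(V\oplus K)$, with
homogeneous coordinates $[f:z]$, and identify the hyperplane $z=0$
with $\mathbb P(V)$. Set
$$X=\overline V\times B,$$
and let $\pi:X\to B$ be the projection. The map
$([f:z],b)\mapsto f/z+b$ identifies the open set $z\neq0$ with $W$.
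Fix a linear form $\lambda$ on $W$, and let $\mathscr G$ be the
extension by zero of $\Lp(F+\lambda)$ from $W^\times$ to $X$.

We say a point of $X$ is {\it good} if it lies in the image of a smooth
morphism $X'\to X$ with the following property: There exist a smooth
variety $S$, a morphism $\rho:X'\to S$, a sheaf $\mathscr H$ on $S$ and
a lisse sheaf $\mathscr M$ on $X'$ such that
$$(\rho,\pi):X'\to S\times B\hbox{ is smooth},\qquad
\mathscr G|_{X'}\cong\rho^\ast\mathscr H\otimes\mathscr M.$$
Since smooth morphisms are open, the good points form an open subset of
$X$.

\begin{lemma} If $f^0\in V$ is transversal, then $([f^0:0],b^0)$ is
good for every $b^0\in B$.
\end{lemma}

\begin{proof} Let $D_0$, $W_0$, $T_0$ and $\mathrm{pr}$ be those
attached to $f^0$. Write $F=F_{\mathrm I}+F_{\mathrm{II}}$, where
$F_{\mathrm I}=\sum_{x\in D_0}F_x$. Let $X_1$ be the variety of triples
$(f,z,b)\in V\times\mathbb A^1\times B$ such that $f\neq0$, and $f+zb$
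does not vanish on $D-D_0$. It is smooth over $X$ and contains
$(f^0,0,b^0)$. The inverse image of $\mathscr G$ on $X_1$ is the
extension by zero of
\begin{equation}
\Lp\Big(z^{-k}F(f+zb)+\frac{\lambda(f)}{z}+\lambda(b)\Big)
\end{equation}
from the open set where $z\neq0$ and $\mathrm{pr}(f+zb)$ is a unit.

Introduce new variables $\tau\in K^{\dim W_0}$ and $g\in V$, and set
$\tilde f=f+zg$. Let $X_2$ be the open subset of
$X_1\times K^{\dim W_0}\times V$ where $z\tau\in T_0$. Consider
$$E=\frac1z\Big((z\tau)\cdot\mathrm{pr}(\tilde f)
-\mathrm{pr}(f+zb)\Big).$$
The expression in the parentheses vanishes for $z=0$. So $E$ is a
morphism $X_2\to W_0$, and by Lemma 1.2 (ii) we have
$$E|_{z=0}=\Delta_f(\tau)+\mathrm{pr}(g)-\mathrm{pr}(b).$$
Here $\Delta_f$ is formed with respect to the fixed set $D_0$. Since
$f^0$ is transversal, the linear map
$(\tau,g)\mapsto\Delta_{f^0}(\tau)+\mathrm{pr}(g)$ is surjective. Hence
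$E$ has a zero $(f^0,0,b^0,\tau^0,g^0)$. Both $(f,z,b,\tau,g)$ and
$(\tilde f,z,b,\tau,g)$ are coordinate systems on $X_2$, and they agree
on $z=0$. In either system, the partial differential of $E$ with
respect to $(\tau,g)$ at this zero is the above surjective map. By the
Jacobian criterion, the zero has an open neighborhood $X'$ in
$E^{-1}(0)$ on which both morphisms
$$(f,z,b):X'\to X_1,\qquad
(\tilde f,z,b):X'\to V\times\mathbb A^1\times B$$
are smooth.

On $X'$ we have $\mathrm{pr}(f+zb)=(z\tau)\cdot\mathrm{pr}(\tilde f)$.
By Lemma 1.2 (i), $\mathrm{pr}(f+zb)$ is a unit if and only if
$\mathrm{pr}(\tilde f)$ is, and then
$F_{\mathrm I}(f+zb)=F_{\mathrm I}(\tilde f)$. So the function in (4)
is equal to
$$\Big(z^{-k}F_{\mathrm I}(\tilde f)+\frac{\lambda(\tilde f)}{z}\Big)
+\Big(z^{-k}F_{\mathrm{II}}(f+zb)-\lambda(g)+\lambda(b)\Big).$$
Since $k<0$, the second term is regular on the whole of $X'$. Let
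$\mathscr M$ be its Artin-Schreier sheaf. Take
$S=V\times\mathbb A^1$ and $\rho=(\tilde f,z)$, and let $\mathscr H$ be
the Artin-Schreier sheaf of the first term, extended by zero from the
open set where $z\neq0$ and $\mathrm{pr}(\tilde f)$ is a unit. Then
$\mathscr G|_{X'}\cong\rho^\ast\mathscr H\otimes\mathscr M$.
\end{proof}

\begin{remark} The symmetries of $F$ do not preserve $\lambda$. This
causes no harm because in homogeneous coordinates a translation is a
perturbation of order $z$. It is undone by a symmetry and a motion
inside $V$ which are again of order $z$, and these change
$\lambda(f)/z$ only by a regular function. That is why the linear term
in Hypothesis $R^\ast$ can be arbitrary.
\end{remark}

\section{Proofs of Theorems 0.1-0.3}

Denote by $\pD^{\leq a}$ the category of complexes in perverse degrees
$\leq a$, for the middle perversity. A complex on a variety of
dimension $d$ whose cohomology sheaves vanish in degrees $>a$ lies in
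$\pD^{\leq a+d}$. We use the following known results.

\medskip
(a) If $\iota$ is a closed immersion defined by $c$ equations, then
$\iota^!$ maps $\pD^{\leq a}$ into $\pD^{\leq a+c}$. (Apply \cite{BBD}
4.1.10 $c$ times.)

(b) If $C\in\pD^{\leq a}$ is supported on a closed set of dimension at
most $d$, then its compactly supported cohomology vanishes in degrees
$>a+d$ (\cite{BBD} 4.2.4).

(c) Let $B$ be a vector space of dimension $c$. The Fourier
transformation
$$\mathfrak F(C)=R\,\mathrm{pr}_{2!}\big(\mathrm{pr}_1^\ast C\otimes
\Lp(\langle b,\xi\rangle)\big)[c]$$
is an equivalence $D^b_c(B,\Ql)\to D^b_c(B^\ast,\Ql)$ which is exact
for the perverse $t$-structures (\cite{L} 1.2.2.1 and 1.3.2.3).

(d) Let $Z\subset\mathbb A^M$ be defined over $\Fq$ by $M'$ equations,
and let $G$ be a polynomial over $\Fq$. Suppose the equations and $G$
have degree at most $d$. By \cite{K2} Theorem 12, we have
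$$\sum_i\dim H^i_c(Z\otimes K,\Lp(G))\leq3(d+2)^{M+M'}.$$
Suppose furthermore that these groups vanish for $i>i_0$. Then the
Grothendieck trace formula and Deligne's bound on the weights
(\cite{D} 3.3.1) give
$$\bigg|\sum_{y\in Z(\Fq)}\psi(G(y))\bigg|\leq3(d+2)^{M+M'}q^{i_0/2}.$$
(The Betti number bounds of Wan and Zhang \cite{WZ} could be used here
instead.)

\medskip
Keep the notations $X$, $\pi$ and $\mathscr G$ of \S 1. Until the end
of the proof of Theorem 0.3, we write $c=\dim B=h-n$. Fix $b\in B$, and
let
$$\iota:\overline V=\overline V\times\{b\}\to X$$
be the closed immersion. We have $\iota^!\Ql\cong\Ql[-2c]$. So the
canonical morphism
$\iota^\ast\mathscr G\otimes\iota^!\Ql\to\iota^!\mathscr G$ gives a
morphism
$$\theta:\iota^\ast\mathscr G\to\iota^!\mathscr G[2c].$$

\begin{lemma} We have $H^i(\overline V,\iota^!\mathscr G[2c])=0$ for
all $i>n$.
\end{lemma}

\begin{proof} Identify $B^\ast$ with the space of linear forms on $W$
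vanishing on $V$. Since $\pi$ is proper, the base change theorem and
the projection formula show that the stalk of
$\mathfrak F(R\pi_\ast\mathscr G)$ at $\xi\in B^\ast$ is
$$R\Gamma_c\big(W^\times,\Lp(F+\lambda+\xi)\big)[c].$$
By Lemma 1.1, it vanishes in degrees $>h-c$. So
$\mathfrak F(R\pi_\ast\mathscr G)$ lies in $\pD^{\leq h}$, and by (c)
so does $R\pi_\ast\mathscr G$. Let $\iota_b:\{b\}\to B$ be the
inclusion. We have
$$R\Gamma(\overline V,\iota^!\mathscr G)\cong
\iota_b^!R\pi_\ast\mathscr G,$$
and by (a) this complex vanishes in degrees $>h+c=n+2c$.
\end{proof}

\begin{lemma} The morphism $\theta$ is an isomorphism outside a closed
subset of $\overline V$ of dimension at most $\delta+1$.
\end{lemma}

\begin{proof} Let $Z\subset\overline V$ be the closed set of those $y$
for which $(y,b)$ is not good. By Lemma 1.5, the intersection of $Z$
with the hyperplane $\mathbb P(V)$ is contained in $\Sigma$. By Lemma
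1.4 it has dimension at most $\delta$. As $\overline V$ is a projective
space, we get $\dim Z\leq\delta+1$.

It remains to see that $\theta$ is an isomorphism at good points. The
formation of $\theta$ commutes with smooth inverse images, and with
tensoring by lisse sheaves. Apply this to the smooth morphisms
$X'\to X$ and $X'\to S\times B$ in the definition of a good point. We
are reduced to the same assertion for the immersion
$S\times\{b\}\to S\times B$ and the inverse image of $\mathscr H$ on
$S\times B$. This is the relative purity theorem (\cite{SGA4} XVI 3.7).
\end{proof}

\begin{proof}[Proof of Theorem 0.3] The set $b+V$ depends only on $b$
modulo $V$, so we may assume $b\in B$. We have
$$H_c^i\big((b+V)\cap W^\times,\Lp(F+\lambda)\big)
\cong H^i(\overline V,\iota^\ast\mathscr G).$$
Let $C$ be the cone of $\theta$. The sheaf $\iota^\ast\mathscr G$ lies
in $\pD^{\leq n}$. The sheaf $\mathscr G$ lies in $\pD^{\leq h}$, so
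$\iota^!\mathscr G[2c]$ lies in $\pD^{\leq h-c}=\pD^{\leq n}$ by (a).
Hence $C\in\pD^{\leq n}$. By Lemma 2.2 and (b), we have
$H^i(\overline V,C)=0$ for $i>n+\delta+1$. Consider the exact sequence
$$H^{i-1}(\overline V,C)\to H^i(\overline V,\iota^\ast\mathscr G)\to
H^i(\overline V,\iota^!\mathscr G[2c]).$$
For $i>n+\delta+2$, the first term vanishes by what we have just
shown, and the last one by Lemma 2.1.
\end{proof}

\begin{proof}[Proof of Theorem 0.1] Let $h=\deg Q$. Put
$\varepsilon_1=0$ if every prime factor of $Q$ occurs with exponent
less than $p/(r+1)$, and $\varepsilon_1=(r+1)/p$ otherwise. Set
$$C_Q=3q\,(r+3)^{3h}|Q|^{\varepsilon_1}.$$
Then $2^hC_Q=3q|Q|^\varepsilon$, with the first term of $\varepsilon$
omitted when $\varepsilon_1=0$.

First suppose $(A,Q)=1$. We show that the sum is bounded by
$C_Q|I|^{1/2}$. Write $I=\{f\;|\;\deg(f-f_0)<n\}$. We may assume
$1\leq n\leq h$. Apply Theorem 0.3 with
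$$k=-r,\qquad u=r+1,\qquad v=1,\qquad b=f_0\bmod Q.$$
Then $\delta\leq2\varepsilon_1h$. By the residue theorem, we have
$e(A\bar f^{\,r}/Q)=\psi(F(f))$. Choose a linear form $\lambda$ on $W$,
defined over $\Fq$, whose value at $g\in V$ is the coefficient of
$t^{-1}$ in $\beta g$. Up to a factor of absolute value $1$, our sum is
the sum of $\psi(F+\lambda)$ over the $\Fq$-points of
$(b+V)\cap W^\times$. This variety is isomorphic to
$$\{(f,g)\in(b+V)\times W\;|\;fg=1\},$$
which is defined in $\mathbb A^{n+h}$ by $h$ equations of degree at
most $2$. On it, $F+\lambda$ is given by a polynomial of degree at most
$r$. By (d) and Theorem 0.3, the sum is at most
$$3(r+3)^{n+2h}q^{(n+\delta+2)/2}\leq C_Q|I|^{1/2}$$
in absolute value.

In general, let $G=(A,Q)$ be the monic greatest common divisor, and let
$A'=A/G$ and $Q'=Q/G$. If $Q'=1$, the trivial bound
$|I|\leq|I|^{1/2}|G|^{1/2}$ suffices. Suppose $Q'\neq1$, and let $Q''$
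be the product of the primes dividing $Q$ but not $Q'$. By M\"obius
inversion, our sum is equal to
$$\sum_{E\mid Q''}\mu(E)\sum_{g\in I_E,\ (g,Q')=1}
e\Big(\frac{A'\bar E^{\,r}\bar g^{\,r}}{Q'}+\beta Eg\Big),$$
where $E$ is monic, the inverses are taken modulo $Q'$, and
$I_E=\{g\;|\;Eg\in I\}$. There are at most $2^h$ values of $E$. Each
nonempty $I_E$ is an interval with $|I_E|\leq|I|$. Divide it into
intervals of cardinality $L=\min(|I_E|,|Q'|)$, and apply the first case
to each of them. Since $C_{Q'}\leq C_Q$, the inner sum is bounded by
$$C_Q\,\frac{|I_E|}{L^{1/2}}\leq
C_Q\,|I|^{1/2}\max\Big(1,\frac{|I|}{|Q'|}\Big)^{1/2}
\leq C_Q\,|I|^{1/2}|G|^{1/2}.$$
Summing over $E$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem 0.2] On the set of monic polynomials of
degree $d$, the characteristic function of $I$ is an average of
functions of the form $e(\beta'(f-f_0))$ with $f_0\in I$. Since $\beta$
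is arbitrary, we may assume $I$ is the whole of this set.

Let $s=1/t$ and $m=\deg\alpha+2$, so that $q^m=q^2T$ and $m>d+1$. The
Laurent series $s^{-2}\alpha$ has a pole of order $m$ at $s=0$. Let $w$
be its polar part. For any $g\in\Fq[[s]]$, we have
$$e(\alpha g)=\psi\big(\res_{s=0}(wg\,\mathrm ds)\big).$$
Choose a power $p^\nu\geq m$, and a negative integer $k$ such that
$bk\equiv a\bmod p^\nu$. The group $1+sK[s]/(s^m)$ is killed by
$p^\nu$. So we have $\langle f\rangle^c\equiv\langle f\rangle^k\bmod
s^m$. Moreover $p$ does not divide $k(k-1)$, and
$(1-k)b\equiv b-a\bmod p$. We can therefore apply Theorem 0.3 in the
variable $s$, with
$$Q=s^m,\qquad n=d+1,\qquad u=b-a,\qquad v=b.$$
We have $\delta\leq2(|a|+b)m/p$.

The map $f\mapsto\langle f\rangle$ identifies $I$ with the set of
$\Fq$-points of
$$V_1=\{g\in V\;|\;g(0)=1\},$$
and our sum becomes $\sum_{g\in V_1(\Fq)}\psi(F(g)+\lambda(g))$ for a
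suitable linear form $\lambda$. Integrating first over a variable
$\eta\in\mathbb A^1$, we get
$$H_c^{i}\big(V_1,\Lp(F+\lambda)\big)\cong
H^{i+2}_c\Big((V\cap W^\times)\times\mathbb A^1,
\Lp\big(F(g)+\lambda(g)+\eta(g(0)-1)\big)\Big).$$
Theorem 0.3 applies to each fiber of the projection to $\mathbb A^1$,
with the linear form $\lambda(g)+\eta g(0)$. By the Leray spectral
sequence, the above groups vanish for $i>d+\delta+3$.

The map $g\mapsto(g,g^k)$ identifies $V_1$ with the variety of pairs
$(g,y)$ such that $g\in V_1$, $y\in W$, $y(0)=1$, and
$$y^b=g^a\ \hbox{ if }a>0,\qquad y^bg^{-a}=1\ \hbox{ if }a<0.$$
This variety is defined in $\mathbb A^{d+m-1}$ by $m-1$ equations of
degree at most $|a|+b$. On it, $F+\lambda=\res(wy)+\lambda(g)$ has
degree at most $1$. By (d), the sum is bounded by
$$3(|a|+b+2)^{d+2m-2}q^{(d+\delta+3)/2}
\leq3q^{3/2}N^{1/2}(|a|+b+2)^{3m}q^{(|a|+b)m/p}.$$
The last expression is $3q^{3/2}N^{1/2}(q^2T)^\varepsilon$.
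\end{proof}

\section{Distribution of inverses modulo $Q$}

Let $L=q^n$ with $1\leq L\leq|Q|$. By the orthogonality of characters,
for any $y\in\Fq[t]$ we have
\begin{equation}
\frac1L\sum_{|g|<L}e\Big(\frac{gy}{Q}\Big)=
\left\{\begin{array}{ll}
1&\hbox{if the remainder of $y$ modulo $Q$ has norm }<|Q|/L,\\
0&\hbox{otherwise.}
\end{array}\right.
\end{equation}
Both parts of Proposition 0.4 follow from this formula and the case
$r=1$ of Theorem 0.1.

\begin{proof}[Proof of Proposition 0.4] (i) Fix $g_0\in J$, and let
$L=|Q|/|J|$. The elements of $J$ are distinct modulo $Q$. So by (5) we
have
$$R=\frac1L\sum_{|g|<L}e\Big(-\frac{gg_0}{Q}\Big)
\sum_{f\in I,\ (f,Q)=1}e\Big(\frac{gA\bar f}{Q}\Big).$$
For any monic $E$, the number of multiples of $E$ in $I$ differs from
$|I|/|E|$ by at most $1$. By M\"obius inversion, the term $g=0$ differs
from $\varphi(Q)|I||J|/|Q|^2$ by at most $\mathrm d(Q)$. By Theorem
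0.1, the other terms contribute at most
$$3q\,|I|^{1/2}|Q|^\varepsilon\cdot\frac1L\sum_{0<|g|<L}|(g,Q)|^{1/2}.$$
A monic divisor $E$ of $Q$ has at most $L/|E|$ nonzero multiples of
norm less than $L$. Hence
$$\frac1L\sum_{0<|g|<L}|(g,Q)|^{1/2}\leq\sum_{E\mid Q}|E|^{-1/2}
\leq\mathrm d(Q),$$
and (i) follows.

(ii) Fix $g_0\in I$. Open the Kloosterman sums and apply (5) with
$L=|I|$. We get
$$\sum_{g\in I}\mathrm{Kl}(A,g;Q)=|I|\sum_{|f|<|Q|/|I|,\ (f,Q)=1}
e\Big(\frac{A\bar f+g_0f}{Q}\Big).$$
The sum on the right is over an interval of cardinality $|Q|/|I|$. By
Theorem 0.1, it is at most $3q(|Q|/|I|)^{1/2}|Q|^\varepsilon$ in
absolute value. This proves (ii).
\end{proof}

\end{document}
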